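\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bba}{\mathbb{A}}\newcommand{\bbf}{\mathbb{F}}\newcommand{\bbp}{\mathbb{P}}\newcommand{\bbq}{\mathbb{Q}}\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\caf}{\mathcal{F}}\newcommand{\cag}{\mathcal{G}}\newcommand{\cah}{\mathcal{H}}\newcommand{\cak}{\mathcal{K}}\newcommand{\call}{\mathcal{L}}\newcommand{\calp}{\mathcal{P}}\newcommand{\cav}{\mathcal{V}}\newcommand{\caw}{\mathcal{W}}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\sym}{Sym}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\fr}{Fr}\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}\newtheorem{lemma}[theorem]{Lemma}\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}\newtheorem{remark}[theorem]{Remark}
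\numberwithin{equation}{section}

\begin{document}
\title[Ranks and $L$-functions in families]{Ranks and $L$-functions in families of abelian varieties over a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11G10, 11G40; 11G05, 14D05, 14F20}
\keywords{Abelian varieties, Mordell--Weil rank, specialisation, moments of $L$-functions, vanishing cycles}

\begin{abstract}
Let $A$ be a family of abelian varieties over the projective line over $k=\bbf_q(u)$, with irreducible monodromy and a fibre of odd toric rank. Suppose the characteristic is large in terms of the dimension and the degree of the family. With $q$ fixed, we compute the mean of the $L$-functions of the fibres, with a power saving. It follows that infinitely many fibres have the generic analytic rank and infinitely many have analytic rank exactly one more. The number of singular fibres is arbitrary, and no rational or elliptic multisection is needed. In the same range of characteristics, every non-isotrivial elliptic surface over $\bbp^1_k$ has infinitely many Mordell--Weil rank jumps over a quadratic extension of $k$.
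\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a global field and $A$ an abelian variety of dimension $g$ over $K=k(t)$, without constant part. We regard $A$ as a family over $\bbp^1_k$. The specialisation theorems of N\'eron and Silverman \cite{sil} give
\begin{equation}\label{ns}
\rk A_t(k)\geq \rk A(K)
\end{equation}
for almost all $t\in k$. Over number fields, Hindry and Salgado \cite{hs}, following \cite{sal}, show that the inequality is strict infinitely often when the total space is $k$-unirational. They ask whether this holds for every non-constant family. It is equally natural to ask whether equality holds infinitely often.

The unconditional results concern special families. The geometric method, developed further in \cite{ct,ls,as}, starts from a supply of rational points, usually lying on rational or elliptic multisections. Descent requires control of the primes of bad reduction, as in \cite{cts}. Root numbers give conditional results \cite{gm}. The analytic approach is to average the $L$-functions of the fibres, but there are about $X^2$ fibres of height at most $X$, with conductors of size $X^c$, and $c$ grows with the number of singular fibres. The usual methods need $c$ to be small; see \cite{hw} for a recent case.

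We remove this restriction over $k=\bbf_q(u)$, of characteristic $p$. We prove nothing over number fields, where the question remains open. Over function fields, the limit $q\to\infty$ at fixed height is governed by the monodromy theorems of Katz \cite{mmp}; it does not produce infinitely many fibres over one field. For fixed large $q$, homological stability \cite{evw} has given Selmer statistics \cite{el} and moments \cite{bdpw,mpprw} in families of quadratic twists. Those families are parametrised by configuration spaces, and ours are not.

\begin{definition}
The family $A$ has {\it degree at most $d$} if it extends to an abelian scheme outside a curve of bidegree at most $(d,d)$ in $\bbp^1_u\times\bbp^1_t$. It satisfies {\it condition $(\mathrm H)$} if
\begin{enumerate}
\item the Tate module $V_2A$ is absolutely irreducible under the Galois group of $\bar k(t)$;
\item at some point of $\bbp^1(\bar k)$, the fibre of the N\'eron model has odd toric rank.
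\end{enumerate}
\end{definition}

Elliptic surfaces with a multiplicative fibre satisfy $(\mathrm H)$, and so do Jacobians of Lefschetz pencils on surfaces with $b_1=0$.

We write $L(A_t,T)$ for the $L$-function in the variable $T=q^{-s}$, and $r_{\rm an}(A_t)$ for its order at $T=1/q$. The {\it generic analytic rank} $r$, defined in Section \ref{lfun}, is the integer occurring in Nagao's formula \cite{rs,hpw}. It is at least $\rk A(K)$, and Tate's conjecture predicts equality.

\begin{theorem}\label{ranks}
There is a constant $p_0(g,d)$ with the following property. Let $p>p_0(g,d)$, and let $A$ have dimension $g$, degree at most $d$, and satisfy $(\mathrm H)$. As $n\to\infty$, each of the equalities
$$r_{\rm an}(A_t)=r,\qquad r_{\rm an}(A_t)=r+1$$
holds for $q^{2n-o(n)}$ elements $t\in k$ of degree $n$. Moreover:
\begin{enumerate}
\item If $r=\rk A(K)$, for instance if $r=0$, then for $q^{2n-o(n)}$ such $t$ equality holds in \eqref{ns} and $A_t$ satisfies the Birch and Swinnerton-Dyer conjecture.
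\item If $g=1$ and $r=0$, then $\rk A_t(k)=\rk A(K)+1$ for $q^{2n-o(n)}$ such $t$.
\end{enumerate}
\end{theorem}

This follows from an asymptotic formula, which is our main result. Call $t\in k$ {\it admissible} if its graph is transverse to the bad curve, enlarged by finitely many vertical lines as in Section \ref{lfun}. A positive proportion of the $t$ of degree $n$ are admissible.

\begin{theorem}\label{moment}
Under the same hypotheses there is $\eta=\eta(g,d)>0$ such that, uniformly for $|T|\leq 2/q$, the mean of $L(A_t,T)$ over admissible $t$ of degree $n$ is
$$G(T)+O(q^{-\eta n}).$$
Here $G(T)$ is the product of the averaged local factors. It is holomorphic for $|T|\leq q^{-7/8}$ and has order exactly $r$ at $T=1/q$. The mean of the root number of $A_t$ is $O(q^{-\eta n})$.
\end{theorem}

\begin{corollary}\label{ell}
Let $E/K$ be an elliptic curve of degree at most $d$ with $j(E)\notin k$, and let $p$ be large in terms of $d$. There is a quadratic extension $k'/k$ such that
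$$\rk E_t(k')\geq \rk E(k'(t))+1$$
for infinitely many $t\in k$. In particular the $k'$-points of the elliptic surface are Zariski dense.
\end{corollary}

\begin{remark}
When $g\geq2$ or $r\geq1$, the jump in Theorem \ref{ranks} is a jump of the analytic rank. It is a jump of the Mordell--Weil rank if the Tate--Shafarevich group is finite. Under that hypothesis, the root numbers show that the rank jumps for at least half of the admissible $t$, which is the positive proportion expected in \cite{hs}. Non-isotrivial families with constant root number exist when the degree is allowed to grow with $p$ \cite{cch}.
\end{remark}

\begin{remark}
The coefficients of $L(A_t,T)$ are traces of Frobenius on exterior powers of a local system. We show that the high exterior powers have no cohomology in a range of degrees linear in $n$. Combining Artin vanishing with exponential bounds for Betti numbers is a strategy used by Sawin and Shusterman \cite{ss}. The new point is to restrict to a linear space of very degenerate graphs, consisting mostly of multiple vertical lines. Each such line carries a full orthogonal group of local monodromy, and these groups together act on almost all of the local system.
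\end{remark}

\noindent{\bf Examples.} We apply the results to elliptic K3 surfaces and to Jacobians of Lefschetz pencils (Propositions \ref{k3} and \ref{lef}).

\smallskip
\noindent{\bf Plan.} Section \ref{lfun} sets up the sheaves. Section \ref{vc} describes them near a degenerate graph. Section \ref{key} proves the vanishing statement, Lemma \ref{vanish}. The two theorems are proved in Section \ref{mean}, and Section \ref{ex} contains the corollary and the examples.

\section{$L$-functions}\label{lfun}

We assume $(\mathrm H)$ throughout. Cohomology is taken over $\bar\bbf_q$ with $\bbq_2$-coefficients. We choose the prime $2$ because a compact subgroup of $\mathrm{GL}_m(\bbq_2)$ has order prime to $p$ when $p>2^m$. We assume $p>\max(d,4^g)$, and will increase this bound finitely many times. The letter $C$ denotes constants depending only on $g$ and $d$. Implied constants may depend on $A$ and $q$. We use the theory of weights \cite{de} freely.

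Let $\Delta$ be the reduced horizontal part of the bad curve, with equation $F(u;X,Y)=0$ of degree $b\leq d$ in $(X,Y)$. Let $\Sigma\subset\bbp^1_u$ consist of $\infty$, the points below vertical components, and the points over which $\Delta$ is not \'etale. Its degree is bounded in terms of $d$. Let $\Omega$ be the complement of $\Delta\cup(\Sigma\times\bbp^1)$. The groups $H^1$ of the fibres of $A$ form a lisse sheaf $\cav$ on $\Omega$, symplectic and pure of weight $1$. Let $\cag$ be its direct image on $\bbp^1\times\bbp^1$.

The monodromy of $\cav$ is prime to $p$. By Abhyankar's lemma, $\cag$ is lisse along the smooth part of the boundary, and its restriction to a transverse curve is a middle extension. For $a\notin\Sigma$, let $\cag_a$ be its restriction to $\{a\}\times\bbp^1$, and put
$$c=\sum_{\tau\in\bbp^1}\bigl(2g-\dim\cag_{a,\tau}\bigr)\leq 2gd.$$
This number and the geometric monodromy group of $\cag_a$ do not depend on $a$. By $(\mathrm H)$ that group is irreducible and infinite, and one term of the sum is odd. In particular $b\geq2$. An open subgroup of an infinite irreducible group has no invariants, so
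\begin{equation}\label{noinv}
H^0(\bbp^1,f^*\cag_a)=H^2(\bbp^1,f^*\cag_a)=0\quad\text{for every non-constant }f:\bbp^1\to\bbp^1.
\end{equation}
The groups $H^1(\bbp^1,\cag_a)$ form a lisse sheaf $\caw$ on $\bbp^1\setminus\Sigma$, pure of weight $2$. We define $r$ to be the multiplicity of the eigenvalue $q$ of Frobenius on $H^0(\bbp^1\setminus\Sigma,\caw)$.

Let $V=V_n$ be the space of pairs $x=(P,Q)$ of sections of $\mathcal O(n)$ on $\bbp^1_u$, and put $F_x=F(u;P,Q)$. Let $U\subset V$ be the dense affine open set where $F_x$ has only simple zeros, none of them in $\Sigma$. On $U$ the sections $P,Q$ are coprime, since $b\geq 2$. The admissible elements of degree $n$ are the $t=P/Q$ with $x\in U(\bbf_q)$.

Let $\cak$ be the sheaf on $V\times\bbp^1$ obtained by pulling back $\cag$ under $(x,u)\mapsto(u,[P:Q])$ and extending by zero across $P=Q=0$. Let $\pi$ be the projection to $V$. By tameness, the sheaves $R^j\pi_*\cak$ are lisse on $U$. By Bertini's theorem, the fundamental group of a generic graph in $\Omega$ surjects onto that of $\Omega$. Hence only $\cah=R^1\pi_*\cak|_U$ is non-zero. It is orthogonal, pure of weight $2$, and of rank $R=cn+O(1)$ by the Euler characteristic formula. We have
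$$L(A_t,T)=\det(1-T\fr\mid\cah_x).$$

\begin{lemma}\label{lower}
If $t$ is admissible, then $r_{\rm an}(A_t)\geq r$ and \eqref{ns} holds.
\end{lemma}
\begin{proof}
Let $\Gamma_x$ be the part of the graph lying in $\Omega$. The restriction maps $H^1(\Omega,\cav)\to H^1(\Gamma_x,\cav)$ form a morphism of lisse sheaves on $U$. It is injective at the generic point, hence everywhere. The source contains
$$H^1\bigl((\bbp^1\setminus\Sigma)\times\bbp^1,\cag\bigr)=H^0(\bbp^1\setminus\Sigma,\caw),$$
which has weight $2$, and the weight $2$ part of the target is $\cah_x$. This proves the first assertion. By Kummer theory and the Lang--N\'eron theorem, the source also contains $A(K)\otimes\bbq_2$. So a point of infinite order cannot specialise to a torsion point.
\end{proof}

\section{Vanishing cycles}\label{vc}

In this section we work over $\bar\bbf_q$. On strictly local schemes we argue modulo powers of $2$ and pass to the limit.

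\subsection{Decomposition near a degenerate graph}

Fix $x\in V$ with $F_x\neq0$. Let $S$ be the strict localisation of $V$ at $x$, and let $S^\circ$ be the inverse image of $U$. Put $e_a=\ord_aF_x$. Call $a\in\bbp^1$ {\it special} if $e_a\geq2$, or if $e_a\geq1$ and $a\in\Sigma$. We assume $2e_a\leq n+1$ for every special $a$.

Let $a$ be special and let $z$ be the coordinate $u-a$, or $1/u$ if $a=\infty$. By Hensel's lemma, the factor $z^{e_a}$ of $F_x$ lifts to a monic factor $E_a$ of $F(u;P,Q)$ over $S$. Let $W_a$ be the space of pairs of polynomials in $z$ of degree less than $2e_a$, and let $S_a$ be its strict localisation at $x\bmod z^{2e_a}$. Taking the remainder of $(P,Q)$ modulo $E_a^2$ defines
$$\psi_a:S\to S_a.$$
A pair and its remainder have the same factor $E_a$, so $E_a$ is defined over $S_a$. Let $S_a^\circ\subset S_a$ be the locus where its roots are distinct, and also non-zero if $a\in\Sigma$. Then $S^\circ=\bigcap_a\psi_a^{-1}(S_a^\circ)$.

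The first order variation of $E_a$ depends only on that of $(P,Q)$ modulo $z^{e_a}$. Differentiating the division by $E_a^2$, we obtain:
\begin{equation}\label{diff}
\parbox{0.82\textwidth}{$d\psi_a:V\to W_a$ is reduction modulo $z^{2e_a}$, followed by an automorphism of $W_a$ which is the identity modulo $z^{e_a}$.}
\end{equation}
Thus $\psi_a$ is the localisation of a smooth morphism, and it has a section $\sigma_a$.

\begin{lemma}\label{decomp}
There are lisse sheaves $\call_a$ on $S_a^\circ$ such that the semisimplification of $\cah|_{S^\circ}$ is the direct sum of $\bigoplus_a\psi_a^*\call_a$ and a constant sheaf.
\end{lemma}
\begin{proof}
Let $X_a$ be the strict localisation of $S\times\bbp^1$ at $(x,a)$, with projection $\pi_a$ to $S$. Let $\Phi_a$ be the cone of $\cak_{x,a}\to R\pi_{a*}\cak$. The sheaf $\cak$ is universally locally acyclic at the non-special points. Proper base change therefore gives a triangle on $S$,
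\begin{equation}\label{triangle}
R\Gamma(\bbp^1,\cak_x)\longrightarrow R\pi_*\cak\longrightarrow\bigoplus_a\Phi_a ,
\end{equation}
whose first term is constant. These are Deligne's vanishing cycles over a general base, in the case of isolated singularities; see \cite[\S6]{or}. The same triangle exists after any local base change, and at every point of $S$. Comparing these triangles summand by summand shows that $\Phi_a$ is constructible, commutes with local base change, and is lisse over the open set where $\cak|_{X_a}$ is locally acyclic. That open set contains $\psi_a^{-1}(S_a^\circ)$.

We claim that $\Phi_a$ is a pull-back from $S_a$. Stratify $X_a$ by the closed sets $E_a=0$, $z=0$ and $P=Q=0$. These come from the strict localisation $X_a'$ of $S_a\times\bbp^1$. On each stratum, $\cak$ is lisse with monodromy prime to $p$. A smooth morphism is locally acyclic, and locally $1$-aspherical for groups of order prime to $p$ \cite[XV, 2.1]{sga4}. By the second property, the restriction of $\cak$ to each stratum comes from $X_a'$. By the first, so does any extension of such sheaves. Hence $\cak\cong(\sigma_a\psi_a\times1)^*\cak$ on $X_a$, and base change gives $\Phi_a\cong\psi_a^*\sigma_a^*\Phi_a$.

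Let $\call_a$ be the sum of the non-trivial constituents of $H^1(\sigma_a^*\Phi_a)$ on $S_a^\circ$. The map $\pi_1(S^\circ)\to\pi_1(S_a^\circ)$ is surjective, because $S$ is normal and $\psi_a$ has a section. The lemma now follows from \eqref{triangle}.
\end{proof}

\subsection{Monodromy of a multiple vertical line}

Put $M=30bc$ and assume $p>2^{Mc}$. We call $a\notin\Sigma$ a {\it block} of $x$ if $z^M$ divides $P$ and $Q$, and $e_a=bM$.

\begin{lemma}\label{block}
If $a$ is a block, then $(M-1)c\leq\rk\call_a\leq Mc$, and $H^0(S_a^\circ,\wedge^i\call_a)=0$ for $i>c$.
\end{lemma}
\begin{proof}
Write $x=z^M(P_1,Q_1)$. After a linear change of $(X,Y)$, we may assume that $(P_1,Q_1)=(1,0)$ at $z=0$. Then $\cag_a$ is lisse at $\infty$. Let $B$ be the space of monic polynomials $f(w)$ of degree $M$. On the open set where no critical value of $f$ lies on $\Delta$, the groups
$$\calp_f=H^1(\bbp^1,f^*\cag_a)/H^1(\bbp^1,\cag_a)$$
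form a pure orthogonal lisse sheaf $\calp$ of rank $(M-1)c$.

\smallskip
\textbf{1) The geometric monodromy group $H$ of $\calp$ is the full orthogonal group.} We follow the moment method of Larsen and Katz \cite{mmp}. Let $\bbf$ be a large finite field of definition. Let $\varphi$ be the trace function of $\cag_a$ on $\bba^1(\bbf)$, divided by $|\bbf|^{1/2}$, minus its mean. It is real and bounded, and its variance tends to $1$ by irreducibility. The normalised trace of $\calp$ at $f$ is
$$-|\bbf|^{-1/2}\sum_{w\in\bbf}\varphi(f(w)).$$
For $f$ uniform in $B(\bbf)$, the values at any eight distinct points are independent and uniform. So the eighth moment of this sum tends to $105$, and $\dim\End_H(\calp^{\otimes4})\leq105$. A reductive subgroup of $\mathrm O_m$, $m\geq5$, with this property contains $\mathrm{SO}_m$ \cite[Theorem 1.4]{gt}.

Now take a general $f$ and consider the pencil $f+y$, $y\in\bba^1$. The pull-back of $\cag_a$ to $\bbp^1_w\times\bba^1_y$ is self-dual up to shift, because the map is smooth over the singular points of $\cag_a$. By \eqref{noinv}, its direct image on $\bba^1_y$ lies in degree $1$. Being self-dual, this direct image is a middle extension. Choose $\tau$ with $2g-\dim\cag_{a,\tau}$ odd, and choose $y$ so that exactly one simple critical value lies on $\Delta$, at $\tau$. By the Euler characteristic formula, the stalk at $y$ drops by this odd number. A generator $\gamma$ of the inertia group, which acts tamely, thus has $\rk(\gamma-1)$ odd. An orthogonal transformation satisfies $\det\gamma=(-1)^{\rk(\gamma-1)}$, so $H$ is the full orthogonal group.

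\smallskip
\textbf{2) Comparison with $\call_a$.} Let $\mathcal T$ be the henselisation of $\bba^1_\lambda\times B$ at the generic point of $\lambda=0$. Map $\mathcal T$ to $S$ by
$$(\lambda,f)\longmapsto\bigl(\lambda^Mf(z/\lambda)P_1,\ z^MQ_1+\lambda^M\bigr).$$
Blow up $z=\lambda=0$ in $\mathcal T\times\bbp^1$, and put $w=z/\lambda$. On the exceptional line, $[P:Q]$ reduces to $[f(w):1]$. In particular the $bM$ roots of $E_a$ are distinct at the generic point of $\mathcal T$, which therefore maps to $S_a^\circ$.

Since $\cak_{x,a}=0$, the stalk of $\Phi_a$ at this generic point is the cohomology of the exceptional line with coefficients in the nearby cycles. On $\bba^1_w$ the nearby cycles are $f^*\cag_a$, by tameness and transversality. At the node $w=\infty$, the map $[P:Q]$ extends with value $\infty$, so the sheaf on the generic fibre is constant nearby. The nearby cycles there have dimension $2g$ in each of the degrees $0$ and $1$, with trivial Galois action.

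So, under the Galois group of the fraction field of $\mathcal T$, the constituents of $H^1(\Phi_a)$ are one copy of $\calp$ and at most $\dim H^1(\bbp^1,\cag_a)+4g=c$ trivial representations. The same holds for $\call_a$, which gives the bounds on its rank. For $i>c$, the constituents of $\wedge^i\call_a$ under this group are of the form $\wedge^j\calp$ with $j\geq1$. They are non-trivial by the first step.
\end{proof}

\subsection{Independence of the blocks}

We cannot control $x$ modulo $z^{2bM}$ at all its blocks simultaneously, since $V$ is too small. The next two lemmas show that control modulo $z^M$ suffices. For $a\notin\Sigma$, let $W$ be the space of pairs of polynomials of degree less than $2bM$ in $z=u-a$. Let $N\subset W$ be the subspace of pairs divisible by $z^M$.

\begin{lemma}\label{resol}
If $p$ is large in terms of $d$ and $M$, then for every $a\notin\Sigma$ there is a dense open cone $N_a\subset N$ with the following property. If $x\bmod z^{2bM}$ lies in $N_a$, then $a$ is a block of $x$, and there is a proper morphism $\rho_a:\tilde S_a\to S_a$ such that:
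\begin{enumerate}
\item $\tilde S_a$ is regular, $\rho_a$ is an isomorphism over $S_a^\circ$, and the complement of $S_a^\circ$ is a divisor with simple normal crossings;
\item if $y$ lies over the closed point and $\xi=(\xi_1,\dots,\xi_\nu)$ are equations of the components through $y$, then $d\rho_a(\ker d\xi)\supset N$ at $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W'$ be the \'etale $W$-scheme of factorisations $F(u;P,Q)=EE'$, with $E$ monic of degree $bM$ and coprime to $E'$. A dense open subset of $N$ lifts to $W'$ by $E=z^{bM}$.

In characteristic zero, take an embedded resolution of the discriminant of $E$. In each stratum of the normal crossings divisor, partition the inverse image of $N$ into smooth pieces. By generic smoothness, all the pieces are smooth over a dense open subset of $N$. This gives (2).

The coefficients of $F(a+z;X,Y)$, with $F(a;X,Y)$ separable, vary in a scheme of finite type over $\bbz$. Perform the construction at a generic point of characteristic zero, spread it out, and continue by noetherian induction. What remains lies over finitely many primes, depending only on $d$ and $M$. Finally, $E$ is invariant under scaling of $(P,Q)$, so we may replace the open set by the cone it generates.
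\end{proof}

Call a block {\it good} if $x\bmod z^{2bM}\in N_a$.

\begin{lemma}\label{kunneth}
Suppose that $x$ has $s'$ good blocks, and that $s'M+2\sum e_a\leq n+1$, the sum being over the other special points. Let $\caf_a$ be lisse on $S_a^\circ$, with monodromy prime to $p$ when $a$ is a good block. Then
$$R\Gamma\Bigl(S^\circ,\bigotimes_a\psi_a^*\caf_a\Bigr)\cong\bigotimes_aR\Gamma(S_a^\circ,\caf_a).$$
\end{lemma}
\begin{proof}
For a good block take $\rho_a$ as above, and for the other special points let $\rho_a$ be the identity. Let $\tilde S\to S$ be the fibre product of the pull-backs of all the $\rho_a$, with maps $\tilde\psi_a:\tilde S\to\tilde S_a$. It is proper, it is an isomorphism over $S^\circ$, and its closed fibre is the product of the closed fibres of the $\rho_a$.

Let $y=(y_a)$ be a closed point of that fibre. For a good block, let $\xi_a$ be the map to $\bba^{\nu_a}$ given near $y_a$ by the equations of the boundary. For the other points, let $\xi_a$ be the map $S_a\to W_a$. By \eqref{diff} and the Chinese remainder theorem, $V$ surjects onto
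$$\bigoplus_{\rm good}W_a/N\ \oplus\ \bigoplus_{\rm other}W_a.$$
By Lemma \ref{resol}(2), the map $V\oplus\bigoplus_a\ker d\xi_a\to\bigoplus_aW_a$ is then surjective. The Jacobian criterion shows that $(\xi_a\tilde\psi_a)_a$ is smooth at $y$.

By Abhyankar's lemma, each $\caf_a$ is a pull-back under $\xi_a$ on the strict localisation at $y_a$. Let $j$ and $j_a$ denote the inclusions of $S^\circ$ in $\tilde S$ and of $S_a^\circ$ in $\tilde S_a$. Smooth base change and the K\"unneth formula for direct images \cite[Th.\ finitude]{sga45} show that
$$\bigotimes_a\tilde\psi_a^*Rj_{a*}\caf_a\longrightarrow Rj_*\bigotimes_a\psi_a^*\caf_a$$
is an isomorphism at $y$. Take cohomology on the closed fibre and apply proper base change.
\end{proof}

\section{A key lemma}\label{key}

For $x\in V_m$, let $\mu(x)$ be the sum of the $e_a$ over the special points, with $\mu(x)=\infty$ if $F_x=0$.

\begin{lemma}\label{codim}
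For $1\leq\mu\leq m$, the locus $\mu(x)\geq\mu$ has codimension at least $\mu/(2b)$ in $V_m$.
\end{lemma}
\begin{proof}
Fix a point $a$. Among pairs modulo $z^e$, the condition $z^e\mid F_x$ has codimension at least $e/b$. To see this, make a linear change so that the coefficient of $X^b$ in $F$ is a unit at $a$, and fix $Q$. Then $P$ must agree to order $e/b$ with one of the $b$ roots of $F(u;X,Q)$.

If $a\notin\Sigma$ and $e\geq2$, the codimension is also at least $2$, since $F(a;X,Y)$ is smooth away from the origin. Letting $a$ move leaves codimension at least $\max(2,e/b)-1\geq e/(2b)$.

If $\mu(x)\geq\mu$, then $F_x$ vanishes on a divisor of degree $\mu$ or $\mu+1$ whose points outside $\Sigma$ have multiplicity at least $2$. The conditions at its points are independent, because its degree is at most $m+1$.
\end{proof}

\begin{lemma}\label{vanish}
Put $\kappa=\lfloor n/(20bM^2)\rfloor$. For $n$ large,
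$$H^j(U,\wedge^i\cah)=0\qquad\text{whenever } i>\frac n{6b}\text{ and } j\leq\kappa.$$
\end{lemma}
\begin{proof}
\textbf{1) A linear space of degenerate graphs.} Put $s=\lfloor n/(M+1)\rfloor$ and $m=n-sM$, so that $n/(M+1)\leq m\leq n/(M+1)+M$. Choose distinct points $a_1,\dots,a_s\in\bar\bbf_q$ outside $\Sigma$, and put $h=\prod(u-a_l)^M$. Consider the two cones in $V_m$ consisting of
\begin{enumerate}
\item[(a)] the $y$ with $\mu(y)\geq2b(\kappa+1)$;
\item[(b)] the $y$ for which more than $\kappa$ of the $a_l$ fail to be good blocks of $hy$.
\end{enumerate}
Both have codimension at least $\kappa+1$. For (a) this is Lemma \ref{codim}. For (b), each failure is a proper closed condition on $y$ modulo $(u-a_l)^{2bM}$, and any $\kappa+1$ of these are independent since $2bM(\kappa+1)\leq m$.

Choose a subspace $Z'\subset V_m$ of dimension $\kappa+1$ meeting the closures of both cones only at $0$. Let $Z\subset\bbp(V)$ be the projective space of $hZ'$. It has dimension $\kappa$.

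\smallskip
\textbf{2) Local vanishing.} Let $x=hy$ with $0\neq y\in Z'$. Set aside $s'\geq s-\kappa$ good blocks among the $a_l$, and treat all remaining special points as the ``other'' points of Lemma \ref{kunneth}, whose proof allows this. The multiplicities of those points sum to at most
$$\kappa(bM+1)+2b(\kappa+1)\leq5bM\kappa\leq m/2.$$
So the hypothesis of Lemma \ref{kunneth} holds.

By Lemma \ref{decomp}, the sheaf $\wedge^i\cah|_{S^\circ}$ is an iterated extension of sheaves $\bigotimes_a\psi_a^*\wedge^{i_a}\call_a$, where $i-\sum i_a$ is at most the rank of the constant summand. At a block, $\call_a$ has rank at most $Mc$, so its monodromy is prime to $p$. By Lemmas \ref{block} and \ref{kunneth}, such a tensor product has no cohomology in degrees below the number of chosen blocks with $i_a>c$.

Suppose this number is at most $\kappa$. The chosen blocks then contribute at most $sc+\kappa Mc$ to $i$. All the other summands together have rank at most $R-(s-\kappa)(M-1)c$. Since $R=c(sM+m)+O(1)$, we get
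$$i\leq c(m+2s+2\kappa M)+O(1)\leq\frac{4cn}M<\frac n{6b},$$
contrary to hypothesis. Hence $H^j(S^\circ,\wedge^i\cah)=0$ for $j\leq\kappa$.

\smallskip
\textbf{3) Global vanishing.} The set $U$ and the sheaf $\cah$ descend to $\bbp=\bbp(V)$, which has dimension $2n+1$. Let $\iota$ be the inclusion of $U/\mathbb G_m$, and put $\caf=R\iota_*\wedge^i\cah$. By the second step, $\caf|_Z$ lies in degrees greater than $\kappa$.

The complement of $Z$ is a union of $2n+1-\kappa$ affine open sets. By Artin's vanishing theorem, its cohomological dimension is at most $2(2n+1)-\kappa-1$. Apply this to $\iota_!\wedge^i\cah^\vee$ and use duality: we find $H^j_c(\bbp\setminus Z,\caf)=0$ for $j\leq\kappa$. Therefore $H^j(\bbp,\caf)=0$ for $j\leq\kappa$. The Leray spectral sequence of $U\to U/\mathbb G_m$ finishes the proof.
\end{proof}

To use this with $q$ fixed, we need an exponential bound for the remaining cohomology.

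\begin{lemma}\label{betti}
For all $i$ we have $\sum_j\dim H^j(U,\wedge^i\cah)\leq C^n$.
\end{lemma}
\begin{proof}
Let $U_l$ be a general affine linear section of $U$ of codimension $l$. As in \cite{katz}, Artin vanishing and the affine weak Lefschetz theorem bound the sum by $\sum_l2^l|\chi(U_l,\wedge^i\cah)|$. So it suffices to bound these Euler characteristics. By the symmetric K\"unneth formula \cite[XVII, 5.5]{sga4},
$$(-1)^i\chi(U_l,\wedge^i\cah)=\chi_c\bigl(U_l\times\sym^i\bbp^1,\cak^{(i)}\bigr),$$
where $\cak^{(i)}$ has stalk $\bigotimes_y\sym^{m_y}\cak_{x,y}$ at $(x,\sum m_yy)$.

Stratify so that, up to universal homeomorphism, the points $y$ form an \'etale covering along which $\cak$ is lisse. By a theorem of Deligne \cite{il}, the Euler characteristic of a lisse sheaf depends only on the traces of the pro-$p$ elements of the fundamental group. Such an element permutes the points $y$. As $\cak$ has monodromy prime to $p$, its trace is the product, over its cycles, of $\dim\sym^{m_y}\cak_{x,y}$. We may therefore replace $\cak$ by the direct sum, over $1\leq\nu\leq2g$, of the constant sheaves on the loci $\rk\cak\geq\nu$, extended by zero.

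This replaces $\cah$ by the sum of a virtual constant sheaf of bounded rank and of the permutation sheaves on the zeros of $F_\nu(u;P,Q)$, for $2g$ factors $F_\nu$ of $F$. The signs in their exterior powers may be ignored, since $p$ is odd. We are left with at most $C^n$ terms $\pm\chi_c(X)$, where
$$X=\{(x,(D_\nu,D'_\nu)_\nu):\ x\in U_l,\ F_\nu(u;P,Q)=D_\nu D_\nu'\}$$
and the $D_\nu$ are monic of given degrees.

The condition $x\in U$ says that the product of $F_x$ with the equation of $\Sigma\setminus\{\infty\}$ has full degree and is coprime to its derivative. Adjoin the inverse of its leading coefficient, and the coefficients of the unique B\'ezout identity of minimal degree. Then $X$ is defined in $\bba^{N'}$ by $N''$ equations of degree at most $\delta$, with $N',N''\leq Cn$ and $\delta\leq C$. Bombieri's bound $|\chi_c(X)|\leq(4\delta+9)^{N'+N''}$, from \cite{bo} and recalled in \cite{katz}, gives the result.
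\end{proof}

\section{Families of $L$-functions}\label{mean}

For a place $v$ of $k$, put $|v|=q^{\deg v}$ and
$$L_v(x,T)=\det(1-T^{\deg v}\fr_v\mid\cak_{x,v})^{-1}.$$
This depends only on $x$ modulo $v$. Let $\beta_v(x)$ be the indicator of $v^2\mid F_x$ if $v\notin\Sigma$, and of $v\mid F_x$ if $v\in\Sigma$. For $v\notin\Sigma$ its mean is at most $(b+1)|v|^{-2}$. So for $q$ large, the product $\theta$ of the means of the $1-\beta_v$ is positive. Let $G_v(T)$ be the mean of $L_v(x,T)$ over the pairs modulo $v^2$ with $\beta_v=0$, and define
$$G(T)=\prod_vG_v(T)=\sum_i\gamma_iT^i.$$

\begin{lemma}\label{euler}
The function $G$ is holomorphic for $|T|\leq q^{-7/8}$ and has order exactly $r$ at $T=1/q$.
\end{lemma}
\begin{proof}
Let $v\notin\Sigma$. Given $\beta_v=0$, the point $[P:Q]$ modulo $v$ is uniformly distributed, except that points of $\Delta$ have relative weight $1-|v|^{-1}$. By the trace formula, the coefficient of $T^{\deg v}$ in $G_v$ is
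$$-|v|^{-1}\tr(\fr_v\mid\caw)+O(|v|^{-1}).$$
The symmetric square of an irreducible symplectic representation has no invariants, so the coefficient of $T^{2\deg v}$ is $O(|v|^{1/2})$. That of $T^{l\deg v}$ is $O(l^{2g}|v|^{l/2})$. Hence, for $|T|\leq q^{-7/8}$,
$$G_v(T)=\det\bigl(1-(T/q)^{\deg v}\fr_v\mid\caw\bigr)\bigl(1+O(|v|^{-9/8})\bigr).$$
Thus $G(T)$ is the product of
$$\frac{\det\bigl(1-(T/q)\fr\mid H^2_c(\bbp^1\setminus\Sigma,\caw)\bigr)}{\det\bigl(1-(T/q)\fr\mid H^1_c(\bbp^1\setminus\Sigma,\caw)\bigr)}$$
and an Euler product converging normally on a slightly larger disc. That Euler product is non-zero at $1/q$, because each $G_v(1/q)$ is a mean of positive numbers. The denominator has no zero with $|T|<q^{-1/2}$. Since $\caw$ is geometrically semisimple, $H_c^2=H^0(-1)$, so the numerator has order $r$ at $1/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Write $\prod_vL_v(x,T)=\sum_ic_i(x)T^i$, and put
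$$m_i=q^{-\dim V}\sum_{x\in U(\bbf_q)}c_i(x).$$
On $U$, the number $(-1)^ic_i(x)$ is the trace of Frobenius on $\wedge^i\cah$, which is geometrically self-dual and pure of weight $2i$. Lemmas \ref{vanish} and \ref{betti}, Poincar\'e duality and the trace formula give
\begin{equation}\label{long}
|m_i|\leq C^nq^{i-\kappa/2}\qquad\text{for } i>n/(6b).
\end{equation}

Now let $i\leq n/(6b)$. We have $c_i(x)=\sum_{\deg D=i}\lambda_x(D)$, the sum being over effective divisors. Here $\lambda_x(D)$ depends only on $x$ modulo $D$, and $|\lambda_x(D)|\leq(2g)^iq^{i/2}$. The sum of these bounds is $O(C^nq^{i+n/(12b)})$.

The indicator of $U$ is $\prod_v(1-\beta_v)$. Expand it as a sum over reduced divisors $D'$, and keep the terms with $\deg D'\leq n/4$. If $F_x=0$, the truncated sum is $0$, because the reciprocal of the zeta function of $\bbp^1$ is $(1-T)(1-qT)$. If $F_x\neq0$, the truncated sum is at most $C^n$ in absolute value, and it is exact unless $F_x$ is divisible by the square of a monic polynomial of degree $\lfloor n/5\rfloor$ over $\bar\bbf_q$. By Lemma \ref{codim}, this last locus has codimension at least $\lfloor n/5\rfloor/b$. By B\'ezout's theorem, the components of its closure have total degree at most $C^n$. So it contains a proportion $O(C^nq^{-n/(5b)})$ of $V(\bbf_q)$.

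In the truncated sum $\deg D+2\deg D'\leq n$, so the mean over $V(\bbf_q)$ is a product of local means. The local means of the omitted $D'$ sum to $O(C^nq^{-n/4})$. Altogether,
\begin{equation}\label{short}
m_i=\theta\gamma_i+O\bigl(C^nq^{i-n/(10b)}\bigr)\qquad\text{for } i\leq n/(6b).
\end{equation}

The mean of $L(A_t,T)$ is $\sum_{i\leq R}m_iT^i/m_0$, and $\gamma_i=O(q^{7i/8})$ by Lemma \ref{euler}. Once $q$ is large in terms of $g$ and $d$, the factors $C^n$ and $2^R$ are absorbed by half of the savings in \eqref{long} and \eqref{short}. This gives the asymptotic formula. The root number is $q^{-R}c_R(x)$, so the last assertion is the case $i=R$ of \eqref{long}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ranks}]
For admissible $t$ of degree $n$, write
$$e^{-Rz/2}L(A_t,e^z/q)=\sum_j\Lambda_j(t)z^j.$$
This function of $z$ is even or odd, by the functional equation, and it vanishes to order at least $r$, by Lemma \ref{lower}. So for $j=r$ and for $j=r+1$, we have $\Lambda_j(t)\neq0$ if and only if $r_{\rm an}(A_t)=j$.

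Write $G(e^z/q)=\gamma z^r+\cdots$ with $\gamma\neq0$. By Theorem \ref{moment} and Cauchy's formula, the mean of $\Lambda_r$ is $\gamma+o(1)$, and the mean of $\Lambda_{r+1}$ is $-\gamma R/2+O(1)$.

For fixed $l$, the trace of $\fr^l$ on $\cah_x$ is at most $2g(q^l+1)q^{l/2}$ in absolute value, while $R\to\infty$. So the normalised eigenvalues equidistribute on the unit circle, uniformly in $t$. The function $\log|1-\zeta|$ on the circle is upper semicontinuous with mean zero. It follows that $|L(A_t,T)|\leq q^{o(n)}$ for $|T|=1/q$, and so $|\Lambda_j(t)|\leq q^{o(n)}$ for fixed $j$. There are $\asymp q^{2n}$ admissible $t$, and the two counts follow.

We use two known results. First, $\rk A_t(k)\leq r_{\rm an}(A_t)$, and equality implies the full Birch and Swinnerton-Dyer conjecture \cite{kt}. With Lemma \ref{lower}, this gives $\rk A(K)\leq r$ and assertion (1). Second, an elliptic curve of analytic rank one over a global function field has rank one \cite{qiu}. This gives (2).
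\end{proof}

\section{Examples}\label{ex}

\subsection{Elliptic surfaces}

An elliptic surface with a multiplicative fibre satisfies $(\mathrm H)$. Indeed its geometric monodromy representation is semisimple of rank $2$ and contains a non-trivial unipotent element.

\begin{proof}[Proof of Corollary \ref{ell}]
Let $\tau\in\bbp^1(\bar k)$ be a pole of $j(E)$. We may assume $\tau\neq\infty$. It lies on $\Delta$, so it is separable of degree at most $d$ over $k$. Choose $\phi\in k[t]$ of least degree with $\phi(\tau)=\tau$, $\phi'(\tau)=0$ and $\phi''(\tau)=1$. The pull-back of $E$ by $\phi$ has multiplicative reduction at $\tau$, and its degree is bounded in terms of $d$. Base change cannot lower the generic rank, so we may replace $E$ by this pull-back.

Choose $a\in\bbf_q\setminus\Sigma$. Put $k'=k(\sqrt{u-a})$, and let $E'$ be the corresponding twist. The sheaf $\caw$ of $E'$ is the twist of that of $E$, so inertia at $a$ acts on it by $-1$. Thus $E'$ has $r=0$, and $\rk E(k'(t))=\rk E(K)$. The proof of Theorem \ref{ranks} gives infinitely many $t$, admissible for $E'$ and hence for $E$, with $\rk E'_t(k)=1$. By Lemma \ref{lower}, they satisfy
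$$\rk E_t(k')=\rk E_t(k)+1\geq\rk E(K)+1.\qedhere$$
\end{proof}

Tate's conjecture for the surface makes the extension unnecessary for density.

\begin{proposition}\label{k3}
Let $X\to\bbp^1_k$ be an elliptic K3 surface with a section and a multiplicative fibre, of degree at most $d$. If $p>p_0(1,d)$, then $X(k)$ is Zariski dense.
\end{proposition}
\begin{proof}
If $r=0$, apply Theorem \ref{ranks}(2). If $r>0$, there is a non-zero Galois invariant class in $H^2(X_{\bar k},\bbq_2(1))$ orthogonal to the zero section and to the components of the fibres. Tate's conjecture holds for K3 surfaces over finitely generated fields of odd characteristic \cite{mp}. The Shioda--Tate formula then gives a section of infinite order.
\end{proof}

\subsection{Jacobians of Lefschetz pencils}

\begin{proposition}\label{lef}
Let $X/k$ be a smooth projective geometrically connected surface with $b_1=0$. Let $J$ be the Jacobian of a Lefschetz pencil of genus $g\geq1$ on $X$, of degree at most $d$, and let $p$ be large in terms of $g$ and $d$. Then Theorems \ref{ranks} and \ref{moment} apply to $J$. For $a\in\bbf_q\setminus\Sigma$, the quadratic twist of $J$ by $u-a$ has infinitely many fibres with finite Mordell--Weil and Tate--Shafarevich groups, and infinitely many fibres of analytic rank one.
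\end{proposition}
\begin{proof}
Since $b_1=0$, the vanishing cycles span the $H^1$ of a fibre. They are conjugate, and the monodromy is absolutely irreducible \cite{de}. Each singular fibre therefore has toric rank one, and $(\mathrm H)$ holds. The twist has $r=0$, as in the proof of Corollary \ref{ell}.
\end{proof}

This covers Lefschetz pencils of plane sections of a smooth surface in $\bbp^3$ of any degree at least three.

\end{document}
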